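# Error-correcting membership in optimal space, via good relaxed locally correctable codes with (log n)^{1+o(1)} queries

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chen, Grigorescu and de Wolf constructed error-correcting data structures of length $O(s^{1+\eta}\log n)$ for membership in a set of at most $s$ elements of $[n]$, for each fixed $\eta>0$. We obtain length $O(s^{1+\eta}\log(2n/s))$ with $(1/\eta)^{1+o(1)}$ probes, uniformly in $\eta$. In particular, the information-theoretically optimal length is attained with $(\log s)^{1+o(1)}$ probes. For non-adaptive decoders we prove a lower bound that matches up to the $o(1)$.

The main ingredient is a family of asymptotically good relaxed locally correctable codes with $(\log n)^{1+o(1)}$ queries. The best previous bound was $(\log n)^{2+o(1)}$, and the exponent 1 is optimal.

## 1. Introduction

Logarithms are binary. Hamming distances and weights are relative. We write $\Phi(x)$ for any bound of the form $2^{O(\sqrt{\log x\log\log x})}$, with an absolute implied constant and with $x$ replaced by $\max(x,4)$. Thus $\Phi(x)=x^{o(1)}$.

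### The model

Following [CGW], a *$(t,\tau,\varepsilon,\lambda)$-data structure* of length $N$ for $f:\mathcal X\times\mathcal Q\to\mathcal A$ consists of an encoding $\mathcal E:\mathcal X\to\{0,1\}^N$ and a randomized decoder. For every $x$ and every word $w$ within distance $\tau$ of $\mathcal E(x)$:

1. The decoder probes at most $t$ bits of $w$.
2. On every query $i$, it outputs $f(x,i)$ or $\bot$ with probability at least $1-\varepsilon$.
3. On all but a $\lambda$ fraction of the queries, it outputs $f(x,i)$ with probability at least $1-\varepsilon$.
4. If $w=\mathcal E(x)$, the guarantee in condition 3 holds for every query.

In the problem $\mathrm{Mem}_{n,s}$, the data is a set $S\subseteq[n]$ with $|S|\le s$, and query $i$ asks whether $i\in S$. Counting gives $N=\Omega(s\log(2n/s))$.

A *locally decodable code* (LDC) of radius $\tau$ is such a structure for $\mathrm{Mem}_{k,k}$ with $\varepsilon=1/3$ and $\lambda=0$. A *relaxed* LDC (RLDC) drops condition 3. A *relaxed locally correctable code* (RLCC) gives the RLDC guarantees for every bit of the codeword. A linear RLCC, encoded systematically, is an RLDC.

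### Best previous results

* For fixed $\varepsilon,\eta>0$, Theorem 1 of [CGW] gives an $(O(1),\tau,\varepsilon,s/2n)$-data structure for $\mathrm{Mem}_{n,s}$ of length $O(s^{1+\eta}\log n)$. The constants, including $\tau$, depend on $\varepsilon$ and $\eta$. It uses the RLDCs of [BGHSV], which have length $k^{1+O(1/q)}$ for a constant number $q$ of queries.
* For RLCCs of constant rate and radius, after [GRR, CY1], Kumar and Mon [KM] achieved polylogarithmically many queries. Cohen and Yankovitz [CY2] achieved $(\log n)^{2+o(1)}$, which is also the best bound for RLDCs.
* Goldberg, Gur and Saraogi [GGS1, GGS2] proved that $q$-query RLDCs of constant radius have length $\Omega(q^{-2}(k/\log k)^{1+1/(3q)})$. At constant rate this gives $q=\Omega(\log k/\log\log k)$. Closing the quadratic gap is posed as an open problem in [GGS1], and the gap remains in [GGS2] (November 2026).
* For membership at length $O(s\log n)$, de Wolf's reduction [dW] with the LDCs of [KMRS] gives $\Phi(s)$ probes. With the codes of [CY2] it gives $(\log s)^{2+o(1)}$ probes, but does not by itself give condition 3.

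### New results

**Theorem 1 (membership).** There are absolute constants $C,\tau>0$ with the following property. For all $1\le s\le n$, all $\eta,\gamma\in(0,1]$ and all $\varepsilon\in(0,1/3]$, the problem $\mathrm{Mem}_{n,s}$ has a non-adaptive $(t,\tau,\varepsilon,\gamma s/n)$-data structure with
$$N\le C\,s^{1+\eta}\log(2n/s),\qquad t\le \eta^{-1}\,\Phi\big(1/(\eta\gamma)\big)\log(1/\varepsilon).$$

Constant $\eta$ and $\gamma=1/2$ give Theorem 1 of [CGW], now with $C$ and $\tau$ independent of $\eta$ and $\varepsilon$. For fixed $\gamma$ and $\varepsilon$, the choice $\eta=1/\log(2s)$ gives **optimal length $O(s\log(2n/s))$ with $(\log s)^{1+o(1)}$ probes**. This rests on our main technical result.

**Theorem 2 (codes).** For every $\rho\in(0,1/2]$ and $n\ge2^{16}$, there is a binary linear RLCC of length $n$, rate at least $1-\rho$, and radius and distance at least $\rho^{O(1)}$, with query complexity
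$$\log n\cdot 2^{O\left((\log\log\log n+\log(1/\rho))^2\right)}.$$
The corrector is non-adaptive and always answers correctly on codewords. For fixed $\rho$, a parity-check matrix can be computed in polynomial time.

**Theorem 3 (lower bound).** There is an absolute constant $c>0$ such that every non-adaptive $(t,\tau,1/3,1)$-data structure for $\mathrm{Mem}_{n,s}$ has length
$$N\ge\frac{\tau}{1000}\,s^{1+c/t}\log(2n/s).$$

Thus the length in Theorem 1 requires $\Omega(\min\{1/\eta,\log s\})$ non-adaptive probes, for every $n$. Taking $n=s$ improves the lower bound for non-adaptive constant-rate RLDCs from $\Omega(\log k/\log\log k)$ to $\Omega(\log k)$.

For adaptive decoders, [GGS2] shows that the exponent 1 of $\log n$ in Theorem 2 is optimal. Restricting to subsets of $[s]$ shows the same for the exponent of $\log s$ at optimal length, whenever $\log n\le(\log s)^{O(1)}$.

**Theorem 4 (general data structures).** There are absolute constants $C,\tau>0$ with the following property. Suppose $f$ has a non-adaptive noiseless data structure of length $N$ with $t$ probes and error $1/3$. Then for all $\eta,\lambda\in(0,1]$ and $\varepsilon\in(0,1/3]$, it has a non-adaptive $(t',\tau,\varepsilon,\lambda)$-data structure of length at most $CN^{1+\eta}$, where
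$$t'\le (t/\eta)\,\Phi\big(t/(\eta\lambda)\big)\log(1/\varepsilon).$$

This also improves Theorem 2 of [CGW], on evaluating degree-$s$ polynomials over $\mathbb Z_n$. For fixed $\zeta>0$, the noiseless structure of Kedlaya and Umans [KU] has length $s^{1+\zeta}\log^{1+o(1)}n$ and makes $\operatorname{polylog}s\cdot\log^{1+o(1)}n$ non-adaptive probes. For fixed $\varepsilon,\lambda$, Theorem 4 with $\eta=1/\log(2N)$ makes it error-correcting within the same two bounds. The length in [CGW] was $(s\log n)^{1+\zeta}$. For this application the codes of [KM] could replace those of Theorem 2.

## 2. Tools

To *amplify* a decoder, run it $O(\log(1/\varepsilon))$ times and output the answer of a strict majority, or $\bot$ if there is none. This reduces the error in conditions 2–4 from $1/3$ to $\varepsilon$.

We use the following published results. Theorem 2 needs only the first.

**(F1) Expanders [GG].** For every $D=64^j$ with $j\ge1$, and every $u\ge1$, there is an explicit $D$-regular bipartite multigraph with $u^2$ vertices per side and normalized second singular value at most $D^{-1/20}$. (Take the double cover of the $2j$-th power of the 8-regular Gabber–Galil graph, whose nontrivial eigenvalues have absolute value at most $5\sqrt2$.)

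**(F2) LDCs [KMRS].** There are constants $C_0,\tau_0>0$ such that for every $k$ there is a non-adaptive LDC $\mathcal L_k:\{0,1\}^k\to\{0,1\}^{C_0k}$ with radius $\tau_0$ and $\Phi(k)$ queries. By padding, we take $C_0$ to be a power of 64.

The theorem in [KMRS] is stated for an infinite family, but its construction covers every $k$. One of the underlying multiplicity codes has binary dimension between $k/\Phi(k)$ and $k$. A direct sum of copies has dimension in $[k,2k]$ and radius $1/\Phi(k)$. Their distance amplification (Lemma 3.2 of the arXiv version) and concatenation then give (F2).

**(F3) Codes with small circuits [Sp].** There are constants $C_1,\delta_1>0$ such that for every $k$ there is a systematic code $\mathrm{Enc}:\{0,1\}^k\to\{0,1\}^{C_1k}$ of distance at least $\delta_1$, computed by a circuit of size $O(k)$.

**(F4) PCPs of proximity [Di], building on [BS].** Fix $\delta>0$. Every circuit of size $m$ has a verifier that makes $O(1)$ non-adaptive queries to an input and to a proof of length $m\operatorname{polylog}m$. Every satisfying input has a proof that is always accepted. An input at distance at least $\delta$ from all satisfying inputs is rejected with probability at least $2/3$, whatever the proof.

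**(F5) Weighted Janson inequality [Ja, RW].** Let $W$ contain each element of a finite set independently with probability $p$. Let $Y=\sum_\omega a_\omega\mathbf 1[P_\omega\subseteq W]$ with all $a_\omega\ge0$. Then for $x>0$,
$$\Pr[Y\le\mathbb EY-x]\le e^{-x^2/(2\Delta)},\qquad \Delta=\sum_{P_\omega\cap P_{\omega'}\ne\emptyset}a_\omega a_{\omega'}\,p^{|P_\omega\cup P_{\omega'}|}.$$
The sum is over ordered pairs, including $\omega=\omega'$.

## 3. The codes: proof of Theorem 2

The *redundancy* of a binary linear code $\mathcal C$ is its codimension divided by its length. A *$(\delta,T)$-test* for $\mathcal C$ takes a coordinate $i$, makes at most $T$ non-adaptive queries to a word, and has two properties:

* It always accepts codewords.
* It rejects $c+e$ with probability at least $1/2$ whenever $c\in\mathcal C$, $e_i=1$, and $e$ has weight at most $\delta$.

A code with such a test has distance greater than $\delta$. It is an RLCC of radius $\delta$ with $2T+1$ queries: run the test twice, output the received bit $i$ if both runs accept, and output $\bot$ otherwise.

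We alternate two operations. One restores the radius, and the other increases the length.

### 3.1 Restoring the radius

This step follows [KM, CY2]. For $\theta\in(0,1/2]$, let $D(\theta)$ be the least power of 64 that is at least $(256/\theta^2)^{20}$.

**Lemma 5.** Let $D=D(\theta)$ and $\alpha\in(0,1]$. Suppose $\mathcal C$ has an $(\alpha,T)$-test and its length $n$ is a power of 4. Then $\mathcal C$ has a linear subcode, with redundancy larger by at most $\theta$, that has a $(1/D,\,T+6D/\alpha)$-test.

*Proof.* If $n<D$, no nonzero word has weight at most $1/D$, and there is nothing to prove. Otherwise $n/D$ is a square. Identify the coordinates with the edges of the graph in (F1).

Put $\sigma=\theta^2/64$, so that $D^{-1/20}\le\sigma/4$ and $1/D\le\sigma^2/4$. At most $2^{2\sqrt\sigma D}=2^{\theta D/4}$ words of length $D$ have weight at most $\sigma$. Choosing random parity checks therefore gives a linear code $\mathcal C_0\subseteq\mathbb F_2^D$ of codimension at most $\lceil\theta D/4\rceil\le\theta D/2$ and distance greater than $\sigma$. Require the bits around every vertex to lie in $\mathcal C_0$. This adds at most $\theta n$ constraints.

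The new test runs the old test. It also samples $\lceil2/\alpha\rceil$ edges and checks the constraints at both endpoints of each. The old test handles errors of weight at most $\alpha$, so suppose $e$ has weight $\mu\in(\alpha,1/D]$.

On each side, at most a $\mu/\sigma$ fraction of the vertices see error weight above $\sigma$. By the expander mixing lemma, the fraction of edges joining two such vertices is at most
$$(\mu/\sigma)^2+(\sigma/4)(\mu/\sigma)\le\mu/2.$$
Every other erroneous edge has an endpoint whose constraint is violated. So each sample causes rejection with probability at least $\alpha/2$, and the test rejects with probability at least $1-1/e$. ∎

### 3.2 Increasing the length

We place bits on the edges of a graph and require the bits around each vertex to lie in an inner code that has a test. An erroneous edge is caught by the inner test at an endpoint, unless that endpoint sees many errors. In that case a few random edges at the endpoint will include another error, and we can continue.

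Done naively, this explores an exponentially growing tree, as in the local correction of expander codes [HOW]. We choose a graph in which the branches merge, using the fact that a rank-two matrix is a sum of two rank-one matrices in many ways. Cayley graphs generated by low-rank matrices were used by Golowich [Go] to build high-dimensional expanders.

Let $\mathbb F$ be the field of size $Q=2^b$, and let $a\ge1$. Put
$$\Sigma=\mathbb F^a\times\mathbb F^a,\qquad \Lambda=\Sigma\times\Sigma,\qquad G=GL_2(\mathbb F).$$
For $z=(u,v)\in\Sigma$, let $\pi(z)=uv^{\mathsf T}$. For $Z=(z,z')\in\Lambda$, let $[Z]_1=z$ and $\pi(Z)=\pi(z)+\pi(z')$.

Identify $Z=((u,v),(u',v'))$ with the pair of $a\times2$ matrices $X=(u\ u')$ and $Y=(v\ v')$. Then $\pi(Z)=XY^{\mathsf T}$. The formula
$$Z^g=(Xg,\;Yg^{-\mathsf T})$$
defines an action of $G$ on $\Lambda$, and $\pi(Z^g)=\pi(Z)$.

**Lemma 6 (sampling).** Let $E\subseteq\Lambda$ have density $\mu>0$. Choose $z\in\Sigma$, $Z\in\Lambda$ and $g_1,h_1,\dots,g_M,h_M\in G$ independently and uniformly. Then
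$$\Pr\Big[\big(z,[Z^{g_r}]_1\big)^{h_r}\notin E\text{ for all }r\in[M]\Big]\le\frac{16}{Q\mu}+e^{-\mu M/2}.$$

*Proof.* For $f:\Sigma\to\mathbb R$, define $Af(Z)=\mathbb E_g\,f([Z^g]_1)$. For fixed $g$, the point $[Z^g]_1=(Xge_1,\,Yg^{-\mathsf T}e_1)$ is uniform in $\Sigma$. Hence $\mathbb E\,Af=\mathbb Ef$. We claim that
$$\operatorname{Var}(Af)\le(2/Q)\operatorname{Var}f.\tag{1}$$

Let $g,g'$ be independent and uniform. The vectors $ge_1$ and $g'e_1$ are parallel with probability $1/(Q+1)$. The same holds for $g^{-\mathsf T}e_1$ and $g'^{-\mathsf T}e_1$. For fixed $g,g'$ with neither pair parallel, $[Z^g]_1$ and $[Z^{g'}]_1$ are independent. For all other $g,g'$, the covariance of their $f$-values is at most $\operatorname{Var}f$. Averaging the covariances over $g,g'$ proves (1).

Now let $F(Z)=\Pr_h[Z^h\in E]$. This function is $G$-invariant, with mean $\mu$ and variance at most $\mu$. Put $f(z)=\mathbb E_{z'}F(z,z')$. By invariance, Cauchy–Schwarz and (1),
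$$\operatorname{Var}f=\operatorname{Cov}\big(F(Z),f([Z]_1)\big)=\operatorname{Cov}(F,Af)\le\sqrt{\mu\cdot(2/Q)\operatorname{Var}f}.$$
So $\operatorname{Var}f\le2\mu/Q$.

Given $z$ and $Z$, the $M$ samples lie in $E$ independently, each with probability
$$p(z,Z)=\mathbb E_g\,F\big(z,[Z^g]_1\big).$$
For fixed $z$, this is $A$ applied to $F(z,\cdot)$. So $p$ has mean $\mu$, and the law of total variance with (1) gives
$$\operatorname{Var}p\le\operatorname{Var}f+(2/Q)\,\mathbb E_z\operatorname{Var}F(z,\cdot)\le4\mu/Q.$$
By Chebyshev's inequality, $\Pr[p<\mu/2]\le16/(Q\mu)$. When $p\ge\mu/2$, all samples miss $E$ with probability at most $e^{-\mu M/2}$. ∎

**Lemma 7 (mixing).** If $z_1,\dots,z_{2a+2}\in\Sigma$ are independent and uniform, then $\sum_j\pi(z_j)$ takes each value with probability at most $2Q^{-a^2}$.

*Proof.* Let $\chi$ be a nontrivial additive character of $\mathbb F$. The Fourier coefficient of the law of $uv^{\mathsf T}$ at a matrix $B$ is
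$$\mathbb E\,\chi(u^{\mathsf T}Bv)=\Pr[Bv=0]=Q^{-\operatorname{rank}B}.$$
At most $Q^{2ar}$ matrices have rank $r$. By Fourier inversion, each value has probability at most $Q^{-a^2}\sum_{r\ge0}Q^{2ar-(2a+2)r}\le2Q^{-a^2}$. ∎

**Lemma 8 (lengthening).** Let $\delta\in(0,1]$ and let $M\ge1$ be an integer with
$$(a+1)M\Big(\frac{16}{Q\delta}+e^{-\delta M/2}\Big)\le\frac18.\tag{2}$$
Suppose a binary linear code $\mathcal C_{\rm in}$ of length $Q^{4a}$ has a $(\delta,T)$-test. Then for every integer $0\le\ell\le a^2b$, there is a binary linear code of length $2^\ell Q^{4a}$, with at most twice the redundancy of $\mathcal C_{\rm in}$, that has a $(\delta/(16M),\,6aM^2T)$-test.

*Proof.* **The code.** Let $V=\mathbb F_2^\ell$. Fix a surjective $\mathbb F_2$-linear map $\phi:\mathbb F^{a\times a}\to V$, and put $\psi=\phi\circ\pi$.

Form a bipartite multigraph whose sides, numbered 0 and 1, are copies of $V$. For each $x\in V$ and $Z\in\Lambda$, an edge with label $Z$ joins $x$ on side 0 to $x+\psi(Z)$ on side 1. Each vertex meets exactly one edge of each label. Since the characteristic is 2, crossing an edge labelled $Z$ in either direction adds $\psi(Z)$.

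Index the coordinates of $\mathcal C_{\rm in}$ by $\Lambda$. The new code consists of the assignments of bits to edges whose restriction to every vertex lies in $\mathcal C_{\rm in}$. Its length and redundancy are as claimed.

**One round of the test.** Given an edge $i$, let $x_*$ be its endpoint on side 0, and put $m=a+1$. Choose independently and uniformly
$$z\in\Sigma,\qquad Z_1,\dots,Z_m\in\Lambda,\qquad g_{j,r},\,h_{j,r}\in G\quad(j\in[m],\ r\in[M]).$$
For $r\in[M]$, put $x_{0,r}=x_*$ and $z_{0,r}=z$. For $j\in[m]$, define
$$(y_{j,r},z_{j,r})=Z_j^{\,g_{j,r}},\qquad x_{j,r}=x_*+\psi(z)+\sum_{k=1}^{j-1}\psi(Z_k)+\psi(y_{j,r}).$$
The vertices $x_{j,1},\dots,x_{j,M}$, taken on side $j\bmod2$, form *layer $j$*.

For $j\ge1$ we have $\psi(y_{j,r})+\psi(z_{j,r})=\psi(Z_j)$, whatever $r$ is. Hence for all $0\le j<m$ and all $r,r'\in[M]$,
$$x_{j+1,r'}=x_{j,r}+\psi(z_{j,r})+\psi(y_{j+1,r'}).$$
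So the edge at $x_{j,r}$ with label
$$(z_{j,r},\,y_{j+1,r'})^{h_{j+1,r'}}\tag{3}$$
ends at $x_{j+1,r'}$. Call these $M$ edges the *forward edges* of $x_{j,r}$.

Run the inner test at $x_*$ on the edge $i$. For every forward edge, run the inner test on that edge at its endpoint in the later layer. Use fresh randomness for each inner test, and reject if any of them rejects. A round makes at most $(1+mM^2)T\le3aM^2T$ non-adaptive queries, and it accepts every codeword.

**Soundness.** Fix an error $e$ of weight at most $\delta/(16M)$ with $e_i=1$. Call a vertex *heavy* if more than a $\delta$ fraction of its edges are erroneous. At most a $1/(16M)$ fraction of each side is heavy. Consider two bad events.

(a) *Some heavy $x_{j,r}$ with $j<m$ has no erroneous forward edge.*

Fix $j$ and $r$. If $j\ge1$, the pair $(y_{j,r},z_{j,r})$ is uniform in $\Sigma^2$ and independent of $z,Z_1,\dots,Z_{j-1}$. So $z_{j,r}$ is uniform and independent of $x_{j,r}$. This also holds for $j=0$. The variables $Z_{j+1}$, $g_{j+1,\cdot}$ and $h_{j+1,\cdot}$ are independent of the pair $(x_{j,r},z_{j,r})$.

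Therefore, conditioned on $x_{j,r}$, the labels (3) have exactly the distribution in Lemma 6. Apply that lemma to the set of erroneous labels at $x_{j,r}$. By (2) and a union bound over the $mM$ pairs $(j,r)$, event (a) has probability at most $1/8$.

(b) *Some vertex of layer $m$ is heavy.*

The difference $x_{m,r}-x_*$ is the image under $\phi$ of a sum of $2m=2a+2$ independent matrices distributed as $\pi(z)$. By Lemma 7 and the surjectivity of $\phi$, it takes each value with probability at most $2/|V|$. So event (b) has probability at most $M\cdot2/(16M)=1/8$.

Suppose neither event occurs. We claim that some inner test is run on an erroneous edge at a vertex that is not heavy. If $x_*$ is not heavy, the first test is such a test. Otherwise take the last layer $j$ that contains a heavy vertex. Since (b) fails, $j<m$. Since (a) fails, this vertex has an erroneous forward edge. The other endpoint of that edge is in layer $j+1$, so it is not heavy. This proves the claim.

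That inner test rejects with probability at least $1/2$. So a round rejects with probability at least $3/8$, and two independent rounds reject with probability at least $39/64>1/2$. ∎

### 3.3 The recursion

Lemma 8 can multiply the logarithm of the length by about $a/4$, and it multiplies the number of queries by $6aM^2$. The ratio of queries to log-length thus grows by only $O(M^2)$ per step, and $O(\log\log\log n)$ steps will suffice.

Let $L_*$ be the least even integer with $2^{L_*}\ge n$. Put
$$d=\lceil\log_{4/3}\log L_*\rceil,\qquad\theta=\rho\,2^{-d-4},\qquad D=D(\theta),\qquad M=D^3.$$
Then $\log L_*\le2^d\le D$, and $\log D=O(\log\log\log n+\log(1/\rho))$.

Let $b(L)=\lceil\log(256LD^4)\rceil$. For a large enough absolute constant $c_0$, we have $b(L)\le\sqrt L/64$ whenever $L\ge L_0:=c_0\log^2D$. For each even $L\le L_*$, we construct a code of length $2^L$ with a $(1/D,T(L))$-test.

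*Base case: $L<L_0$.* The code of all words vacuously has a $(2^{-L-1},0)$-test. Lemma 5 gives redundancy at most $\theta$ and $T(L)\le12D\,2^{L_0}$.

*Recursive step: $L\ge L_0$.* Put $b=b(L)$, $a=\lceil\sqrt{L/b}\,\rceil$ and $L'=4ab$. Since $a\le2\sqrt{L/b}$,
$$L'\le L^{3/4},\qquad aL'\le16L,\qquad 0\le L-L'\le a^2b.$$
Condition (2) holds with $\delta=1/D$. Indeed, $a+1\le L\le2^D$, so its two terms are at most
$$16LD^4/2^b\le1/16\qquad\text{and}\qquad 2^DD^3e^{-D^2/2}\le1/16.$$
Apply Lemma 8 to the code of length $2^{L'}$ with $\ell=L-L'$. Then apply Lemma 5 with $\alpha=1/(16D^4)$. The new redundancy is at most twice the old one plus $\theta$, and
$$T(L)\le6aD^6\,T(L')+96D^5.$$
Hence $R(L)=\max\{1,T(L)/L\}$ satisfies $R(L)\le192D^6R(L')$.

Starting from $L_*$, the recursion has depth at most $d\le\log D$. The resulting code has redundancy at most $2^{d+1}\theta=\rho/8$, and
$$T(L_*)\le L_*\,(192D^6)^d\cdot12D\,2^{L_0}=L_*\,2^{O(\log^2D)}.$$

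Apply Lemma 5 once more, with $\rho/8$ in place of $\theta$. The redundancy is now at most $\rho/4$, and the radius is $1/D(\rho/8)=\rho^{O(1)}$. This adds at most $6D^2$ queries.

Finally, keep the codewords supported on the first $n$ coordinates and delete the other coordinates. The codimension is at most $(\rho/4)2^{L_*}\le\rho n$. The test still works when the deleted coordinates are read as zeros, since this only lowers the relative weight of an error.

The only search in the construction is for the small codes of Lemma 5. It takes time $2^{O(D^2)}$, which is $n^{o(1)}$ for fixed $\rho$. This proves Theorem 2. ∎

## 4. From codes to data structures: proof of Theorem 4

We first cover the whole range of $\eta$.

**Lemma 9.** There is an absolute constant $\delta_0>0$ such that for all $k\ge1$ and $\eta\in(0,1]$ there is a non-adaptive RLDC with $k$ message bits, length $O(k^{1+\eta})$, radius $\delta_0$, and $\eta^{-1}\Phi(1/\eta)$ queries. It always answers correctly on codewords. The implied constants are absolute.

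*Proof.* By padding, assume $k$ is a sufficiently large power of 2. Let $c$ be a large absolute constant. If $k^\eta\le(\log k)^c$, then $\log k=O(\eta^{-1}\log(2/\eta))$, and Theorem 2 with $\rho=1/2$ suffices.

Otherwise we use the construction of [BGHSV] with the proofs of (F4). Let $r$ be the power of 2 in $[k^{\eta/2},2k^{\eta/2})$. Split the message $x$ recursively into $r$ equal blocks, or fewer at the last level, down to single bits. This gives a tree of depth at most $\min\{\lceil2/\eta\rceil,\log k\}$. At each node $v$, store the encoding $\mathrm{Enc}(x_v)$ of its block, using (F3).

For a parent $u$ and child $v$, consider the word at $u$ followed by enough virtual copies of the word at $v$ to double its length. Store a proof of proximity, with parameter $\delta_1/6$, that this string has the form
$$(\mathrm{Enc}(y),\mathrm{Enc}(y_v),\dots,\mathrm{Enc}(y_v))$$
for some $y$, where $y_v$ is the sub-block of $y$ corresponding to $v$. This property has circuits of linear size. The total length so far is $rk\operatorname{polylog}k$, which is $O(k^{1+\eta})$ if $c$ is large enough. Finally, append just enough copies of the root word to make up at least half of the total length.

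The decoder compares the root word with random copies at $O(1)$ random positions. It runs the verifiers along the path to the requested leaf, and reads the leaf word. It outputs the bit encoded there if all checks pass and the leaf word is a codeword. Otherwise it outputs $\bot$. This takes $O(1/\eta)$ queries.

Let the noise be at most $\delta_1/12$. Call a node *intact* if its word is within distance $\delta_1/3$ of the correct word. The appended copies have noise at most $\delta_1/6$. So if the root is not intact, each comparison fails with probability at least $\delta_1/6$, and the decoder outputs $\bot$ with probability at least $2/3$.

If the leaf is intact, the output cannot be the wrong bit. In the remaining case, the path contains an intact parent $u$ with a child that is not intact. The input to their verifier is at distance at least $\delta_1/6$ from every valid string. The second half shows this when $y=x_u$, and the first half shows it when $y\ne x_u$. So that verifier rejects with probability at least $2/3$. ∎

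Condition 3 needs another step, because a decoder that makes many probes may see noise and abort on every query. We reduce the noise it sees, using the expander method of [AEL, KMRS] with LDCs as the inner codes.

**Lemma 10.** There is an absolute constant $\tau>0$ with the following property. For all $N$ and $\beta\in(0,1]$, there are an encoding of strings $y\in\{0,1\}^N$ by $O(N)$ bits and a non-adaptive decoder with $\Phi(1/\beta)$ queries. For every corruption of weight at most $\tau$, there is a set $B\subseteq[N]$ with $|B|\le\beta N$ such that each $y_j$ with $j\notin B$ is decoded correctly with probability at least $2/3$. If there is no corruption, $B$ is empty.

*Proof.* Let $D\ge C_0$ be the least power of 64 with $D^{-1/10}\le\beta\tau_0/8$, and put $k=D/C_0$. If $N\le k$, use $\mathcal L_N$.

Otherwise pad $y$ to $u^2$ blocks of $k$ bits, with $u^2k\le4N$. Assign the blocks to the left vertices of the graph in (F1). Encode each block by $\mathcal L_k$ and write the result on the $D$ edges at its vertex. For each right vertex, store the $\mathcal L_D$-encoding of the bits on its edges. The length is at most $4C_0^2N$.

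Take $\tau=\tau_0^2/2$. Call a right vertex *damaged* if its stored word has noise above $\tau_0$. At most a $\tau_0/2$ fraction of right vertices are damaged. For a random left vertex, the fraction of its edges that lead to damaged vertices has mean at most $\tau_0/2$ and variance at most $D^{-1/10}\tau_0/2$. By Chebyshev's inequality, it exceeds $\tau_0$ with probability at most $\beta/4$. Let $B$ consist of the message positions at these left vertices.

To decode $y_j$, run the decoder of its left block with error $1/6$. Answer its queries with the right decoders, amplified so that their error probabilities at undamaged vertices sum to at most $1/6$. This takes $\Phi(D)=\Phi(1/\beta)$ queries.

Suppose $j\notin B$, and fix the coins of the decoders at damaged vertices. Their answers, together with the true bits on all other edges, form a word within distance $\tau_0$ of the left codeword. With probability at least $5/6$, every query is answered according to this word. So the total error is at most $1/3$. ∎

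*Proof of Theorem 4.* Amplify the noiseless decoder to error $0.01$, and encode its data structure by Lemma 9. Simulate each probe with the RLDC decoder, amplified so that these errors sum to at most $0.01$. Output $\bot$ if any simulated probe returns $\bot$.

This gives an encoding $\mathcal E_1$ of length $N_1=O(N^{1+\eta})$ and a non-adaptive decoder $\mathcal D_1$ with
$$q\le t\log(2t)\,\eta^{-1}\Phi(1/\eta)$$
probes. Without noise, $\mathcal D_1$ is correct with probability at least $0.99$. With noise at most $\delta_0$, it gives a wrong answer other than $\bot$ with probability at most $0.02$.

Next we replicate frequently probed positions, in the spirit of the average smoothness of [BGHSV]. Let $p_j$ be the probability that $\mathcal D_1$ probes position $j$ on a uniformly random query. It does not depend on the data, and $\sum_jp_j\le q$. Make $r_j=1+\lfloor N_1p_j/q\rfloor$ copies of bit $j$. There are at most $2N_1$ copies in all, and $p_j/r_j\le q/N_1$. Encode the resulting string by Lemma 10 with
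$$\beta=\min\{\delta_0/2,\ \lambda/(200q)\}.$$

The final decoder runs $\mathcal D_1$. For each probed position it picks a uniformly random copy and decodes it, amplified to error $0.01/q$. Fix a corruption of weight at most $\tau$. Let $B$ be the exceptional set of copies, so $|B|\le2\beta N_1$.

*Condition 2.* Fix the choice of a copy for every position, and fix the decoding coins for copies in $B$. Define a word that has the decoded value where the chosen copy lies in $B$, and the true value elsewhere. It is within distance $2\beta\le\delta_0$ of $\mathcal E_1(x)$. With probability at least $0.99$, all probes are answered according to this word. So the error is at most $0.03$.

*Conditions 3 and 4.* On a uniformly random query, the probability of using a copy in $B$ is at most $|B|q/N_1\le\lambda/100$. By Markov's inequality, this probability is at most $0.01$ for all but a $\lambda$ fraction of the queries. Those queries are answered correctly with probability at least $0.97$. Without noise, $B$ is empty and this applies to every query.

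Amplifying to error $\varepsilon$ gives $q\,\Phi(q/\lambda)\log(1/\varepsilon)$ probes, which is within the stated bound. ∎

## 5. Membership: proof of Theorem 1

As in [dW, CGW], we split the one-probe scheme of [BMRV] into tables of $O(s)$ bits and protect each table separately. Put
$$\xi=1/100,\qquad m=2^{201}s,\qquad b=\lceil100\log(2n/s)\rceil.$$
Given functions $h_1,\dots,h_b:[n]\to[m]$, let $\Gamma(i)=\{(j,h_j(i)):j\in[b]\}$ be the set of *cells* of $i$. Write $\Gamma(U)=\bigcup_{i\in U}\Gamma(i)$.

**Expansion.** We can choose the functions so that
$$|\Gamma(U)|\ge(1-\xi)\,b\,|U|\qquad\text{whenever }|U|\le2s.\tag{4}$$
To see this, choose them at random and expose the $ub$ cells of a set of size $u\le2s$ one at a time. Each repeats an earlier cell with conditional probability at most $u/m$. So the set violates (4) with probability at most
$$2^{ub}(u/m)^{\xi ub}\le\big(2^{-b}u/(2s)\big)^u.$$
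There are at most $(en/u)^u$ sets of size $u$. The total failure probability is therefore at most $\sum_{u\ge1}4^{-u}<1$.

**The tables.** Given $S$, we assign bits to the cells so that every $i$ has at most $2\xi b$ cells whose bit differs from $\mathbf 1[i\in S]$.

Start with $U=S$. While some $i\notin U$ has more than $2\xi b$ cells in $\Gamma(U)$, add it to $U$. After $s$ additions we would have $|U|\le2s$ and $|\Gamma(U)|<b|U|-2\xi bs$, contradicting (4). So the process stops with $|U|<2s$.

For any nonempty $U'\subseteq U$, inequality (4) shows that at least $(1-2\xi)b|U'|$ cells belong to exactly one element of $U'$. Some element therefore has at least $(1-2\xi)b$ such cells. Removing such elements one at a time gives pairwise disjoint sets $P_i\subseteq\Gamma(i)$ for $i\in U$, each of size at least $(1-2\xi)b$.

Set the cells of $\bigcup_{i\in S}P_i$ to 1 and all other cells to 0. The required property holds for $i\in U$ because of $P_i$, and for $i\notin U$ by the stopping rule.

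**The data structure.** Table $j$ consists of the $m$ bits in the cells $(j,\cdot)$. Apply Theorem 4 to each table, viewed as a one-probe structure for reading its own bits. Use the given $\eta$, error $\xi$, and $\lambda=\gamma\xi s/m$. The total length is
$$O(b\,m^{1+\eta})=O(s^{1+\eta}\log(2n/s)).$$
On query $i$, choose $j\in[b]$ uniformly and decode bit $h_j(i)$ of table $j$. This takes $\eta^{-1}\Phi(1/(\eta\gamma))$ probes.

**Analysis.** Let $\tau'$ be the noise rate of Theorem 4, and take $\tau=\xi\tau'$. At most $\xi b$ tables have noise above $\tau'$. Call these tables *noisy*. A wrong answer requires a noisy table, a cell with the wrong bit, or a decoding error. So it has probability at most $4\xi$, which gives condition 2.

Call a cell *lost* if its table is not noisy but the cell is decoded correctly with probability less than $1-\xi$. At most $\lambda mb=\gamma\xi sb$ cells are lost. A query with at most $2\xi b$ lost cells is answered correctly with probability at least $1-6\xi$.

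Let $U$ be any set of at most $2s$ queries, each with more than $2\xi b$ lost cells. By (4),
$$(1-\xi)b|U|\le|\Gamma(U)|\le\gamma\xi sb+(1-2\xi)b|U|.$$
Hence $|U|\le\gamma s$. Since $\gamma s<2s$, there are at most $\gamma s$ such queries altogether. This is condition 3.

Without noise, no table is noisy and no cell is lost, which gives condition 4. Amplifying to error $\varepsilon$ completes the proof. ∎

## 6. The lower bound: proof of Theorem 3

We show that a sparse random sample of the encoding reveals most of the data. Guessing the heavily probed bits is due to Gur and Lachish [GL]. The good thresholds and the use of Janson's inequality come from [GGS1], and the use of Fano's inequality from [GGS2]. The lower-tail form of the test is that of Carenini's work on property testers, as described in [GGS2]. We add an accounting that loses no factors of $t$ or $\log s$ and gains the factor $\log(2n/s)$.

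Amplify the decoder to error $0.01$, with $q=O(t)$ probes. Put $H=\log(2n/s)$ and $g=\lfloor n/s\rfloor$. Then $g\le2^H$ and $\log(g+1)\ge H/2$.

Fix $s$ disjoint groups of $g$ elements. Form a random set $S$ by choosing, independently in each group, one element or none, uniformly among these $g+1$ options. Distinct sets have distinct encodings, so $N\ge sH/2$.

Let $J=100q$ and $\kappa=(\tau s/2)^{1/J}$. Since $\kappa\ge(\tau/2)s^{1/J}$, it suffices to prove
$$N\ge\kappa sH/500.\tag{5}$$
This is immediate if $\kappa\le100$. Assume $\kappa>100$ and put $p=100/\kappa$. Let $W\subseteq[N]$ contain each position independently with probability $p$. An observer sees $W$ and $\mathcal E(S)|_W$.

**Choosing a threshold.** Fix a query $i$. Let $R_\omega$ be the set probed with coins $\omega$, and give position $u$ the weight $\nu(u)=\Pr_\omega[u\in R_\omega]$. Then $\sum_u\nu(u)\le q$. For $j\ge1$, put
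$$\theta_j=\kappa^{-j}/H,\qquad K_j=\{u:\nu(u)>\theta_j\}.$$
Call $j$ *bad for $\omega$* if, for some $r\ge1$, at least $r$ elements of $R_\omega$ have weights in $(\theta_{j+r},\theta_j]$.

At most $q$ indices are bad for any $\omega$. Indeed, take the least bad $j$ with its witness $r$, charge the indices $j,\dots,j+r-1$ to those $r$ elements, and continue from $j+r$. The weight intervals used are disjoint, so no element is charged twice.

Summing a geometric series for each position also gives $\sum_j\theta_j|K_j|\le2\sum_u\nu(u)\le2q$. So some $j\in[J]$ satisfies
$$\Pr_\omega[j\text{ is bad for }\omega]+\theta_j|K_j|\le3q/J=0.03.$$
Fix this $j$, and write $\theta=\theta_j$, $K=K_j$ and $P_\omega=R_\omega\setminus K$. These depend on $i$ but not on $S$. We have
$$|K|\le1/\theta,\qquad H\le1/\theta\le\tau sH/2\le\tau N.$$
Call $\omega$ *good* if $j$ is not bad for it. For good $\omega$, list $P_\omega$ as $u_1,u_2,\dots$ in order of decreasing weight. Then $\nu(u_r)\le\theta\kappa^{-r}$.

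**The observer's test.** For $\sigma\in\{0,1\}^K$, overwrite the positions $K$ of $\mathcal E(S)$ with $\sigma$. Let $\Omega_\sigma$ be the set of good $\omega$ for which the decoder outputs 0 or $\bot$ on this word. Define
$$Y_\sigma=\sum_{\omega\in\Omega_\sigma}\Pr[\omega]\;p^{-|P_\omega|}\;\mathbf 1[P_\omega\subseteq W].$$
The observer can compute $Y_\sigma$, because it knows every probed bit whenever $P_\omega\subseteq W$. Also $\mathbb E_WY_\sigma=\Pr[\Omega_\sigma]$. The observer declares $i\in S$ if $Y_\sigma\le1/2$ for some $\sigma$.

Suppose $i\in S$. For the true value of $\sigma$, condition 4 gives $\mathbb EY_\sigma\le0.01$. By Markov's inequality, the observer errs with probability at most $0.02$.

Suppose $i\notin S$. Since $|K|\le\tau N$, condition 2 gives $\mathbb EY_\sigma\ge0.96$ for every $\sigma$. To bound $\Delta$ in (F5), fix a good $\omega$. If $u_r$ is the last element of $P_\omega$ that lies in $P_{\omega'}$, then $|P_\omega\cap P_{\omega'}|\le r$. This happens with probability at most $\nu(u_r)$ over $\omega'$. Hence
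$$\Delta=\sum_{\substack{\omega,\omega'\in\Omega_\sigma\\P_\omega\cap P_{\omega'}\ne\emptyset}}\Pr[\omega]\Pr[\omega']\,p^{-|P_\omega\cap P_{\omega'}|}\le\sum_{r\ge1}\theta(\kappa p)^{-r}=\frac{\theta}{99}.$$
By (F5), $\Pr[Y_\sigma\le1/2]\le e^{-10/\theta}$. A union bound over $\sigma$ shows that the observer errs with probability at most $2^{1/\theta}e^{-10/\theta}\le2^{-9H}$.

**Counting information.** By testing every element of a group, the observer recovers the choice made in that group with error at most $0.02+g\,2^{-9H}<0.1$. By Fano's inequality, that choice has conditional entropy at most
$$0.47+0.1\log(g+1)\le0.6\log(g+1).$$
So the observer's view has mutual information at least $0.4\,s\log(g+1)\ge0.2\,sH$ with $S$. Since $W$ is independent of $S$, this information is at most $\mathbb E|W|=pN$. Thus $100N/\kappa\ge0.2\,sH$, which is (5). ∎

## 7. What remains open

We do not know whether $O(\log n)$ queries suffice in Theorem 2, or whether Theorem 3 holds as stated for adaptive decoders. As in [CGW], the hash functions in Theorem 1 are obtained by the probabilistic method. We have not optimized any constants.
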